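\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A computable self-concordant barrier and an interior-point\\ relaxation method for convex polynomial programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We prove that every compact set described by a strictly feasible system of $m$ convex polynomial inequalities of fixed degree in $n$ variables has a self-concordant barrier with parameter $O(n\ln^5(2mn))$ that can be evaluated in deterministic polynomial time. The parameter is optimal up to the logarithmic factor. The classic logarithmic barrier can fail to be self-concordant as soon as one constraint is quartic. Our barrier perturbs the point randomly, penalizes the ratio of the standard deviation of each slack to its mean, and optimizes the covariance of the perturbation. All the moments have closed forms, so no sampling is involved. The resulting interior-point relaxation method solves any convex polynomial program on a box to accuracy $\eps$ in $O(\sqrt n\,\ln(1/\eps))$ Newton steps, up to factors logarithmic in $m$, $n$ and the coefficients. It needs no feasible starting point, constraint qualification or sum-of-squares representation. For an infeasible problem it returns an approximate minimizer of the constraint violation.

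\smallskip
\noindent{\bf Key words:} nonlinear programming, convex polynomial, interior-point method, self-concordant barrier, polynomial complexity

\smallskip
\noindent{\bf AMS subject classifications.} 90C25, 90C30, 90C51, 90C60}

\section{Introduction}

We study the nonlinear program
\begin{equation}\label{nlp}
\min\ f(x)\quad\text{s.t.}\quad c_j(x)\le0,\ j=1,\ldots,m,\qquad x\in[0,1]^n,
\end{equation}
where $f$ and the $c_j$ are convex polynomials on $\R^n$ of degree at most $d$, and $d\ge2$ is fixed. Any bounded box can be scaled to $[0,1]^n$, and a linear equation counts as two inequalities. The usual interior-point approach replaces the inequalities by the logarithmic barrier
\begin{equation}\label{logbar}
-\sum_{j=1}^m\ln(-c_j(x)).
\end{equation}

Liu and Dai \cite{LD} relaxed the logarithmic barrier problem so that slacks and multipliers may take either sign. They proved global convergence for general nonlinear programs without regularity assumptions, but gave no iteration bound. Dai, Diao, Liu and Zhang \cite{DDLZ} recently obtained a polynomial bound for a method of this family on symmetric cone programs. For general smooth constraints, Hinder and Ye \cite{HY} proved a bound that is polynomial in $1/\eps$.

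The standard route to bounds that are logarithmic in $1/\eps$ is self-concordance \cite{NN}. A convex $C^3$ function $F$ on the interior of a convex set is a \emph{$\nu$-self-concordant barrier} if it tends to $+\infty$ at the boundary and
\[
|D^3F(x)[h,h,h]|\le2\big(D^2F(x)[h,h]\big)^{3/2},\qquad \big(DF(x)[h]\big)^2\le\nu D^2F(x)[h,h].
\]
Such a barrier gives a method with $O(\sqrt\nu\ln(1/\eps))$ Newton steps, provided its derivatives can be computed. The function \eqref{logbar} has this property for convex quadratic constraints, and under relative Lipschitz conditions on the Hessians \cite{Jarre,HJRT}. It does not have it for convex quartics (Example \ref{ex1}).

Every convex body has a barrier with $\nu=O(n)$, for instance the universal barrier \cite{NN} or the entropic barrier \cite{BE}. These are defined by high-dimensional integrals, and the known general way to approximate them is random sampling \cite{AH}. Barriers that can be computed deterministically have required special structure. Volumetric barriers exist for linear and quadratic constraints \cite{Vaidya,Ans}, and Lee and Sidford \cite{LS} reached $\nu=O(n\ln^5m)$ for polytopes. Sos-convex constraints have semidefinite representations \cite{HN}, but convex polynomials need not be sos-convex \cite{AP}. Without such structure, polynomial-time algorithms have relied on cutting planes or random walks; see \cite{SSW} for recent work with the ellipsoid method. To our knowledge, no self-concordant barrier with polynomial parameter and deterministic polynomial evaluation cost was known even for one general convex quartic inequality.

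In this paper we construct such a barrier for any number of convex polynomial inequalities. Its parameter is $O(n\ln^5(2mn))$ (Theorem \ref{barrier}), and it can be evaluated to any accuracy in polynomial time (Theorem \ref{evaluate}). Thus the guarantee of Lee and Sidford extends from degree one to every fixed degree. We then give a method for \eqref{nlp} that solves one linear system per iteration and stops after
\[
O\big(\sqrt n\,\ln^5(2mn)\,\ln(2mn\Theta/\eps)\big)
\]
iterations, where $\Theta$ bounds the coefficients (Theorem \ref{complexity}). Cutting-plane methods take a number of iterations linear in $n$. As in \cite{LD}, neither feasibility nor a constraint qualification is assumed.

The construction draws on several earlier ideas. The relaxed slack of \cite{LD} is the average of a positive part under a random perturbation of prescribed width, as in the smoothing of Chen and Mangasarian \cite{CM}. We perturb $x$ instead, as in randomized smoothing \cite{DBW}, and make the width a matrix variable. Optimizing it against a log-determinant is familiar from Gaussian variational inference \cite{CB}. The high power that removes the dependence on $m$ comes from Lewis weights \cite{CP,LS}. Our contribution is the choice of a ratio of moments for nonlinear constraints, and the dimension-free estimates for convex polynomials that make the result self-concordant.

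The paper proceeds as follows. Section 2 defines the relaxation and proves self-concordance. Section 3 describes the algorithm, and Section 4 bounds its complexity. Section 5 contains three examples, and Section 6 concludes.

We write $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. The letter $C$ denotes positive constants that depend only on $d$, and the same holds for the constants in $O(\cdot)$. The relation $A\lesssim B$ means $A\le CB$, in the semidefinite order for symmetric matrices, and $A\asymp B$ means $A\lesssim B\lesssim A$. All these constants can be computed from $d$. Running times count arithmetic operations.

\section{A barrier problem with relaxed slacks}

Let $c_1,\ldots,c_m$ be nonconstant convex polynomials of degree at most $d$. Assume that $X=\{x: c_j(x)\le0\text{ for all }j\}$ is compact and that $X^\circ=\{x:c_j(x)<0\text{ for all }j\}$ is nonempty.

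Let $\omega=\varrho g$, where $g$ is a standard Gaussian vector in $\R^n$ and $\varrho$ is independent and uniform on $[\sqrt{3/7},2\sqrt{3/7}]$. The law of $\omega$ is orthogonally invariant, its moments are rational, and $\E\omega\omega^T=I$. For an invertible matrix $U$ define
\[
t_j(x,U)=-\E c_j(x+U\omega),\qquad \sigma_j(x,U)=\big(\Var c_j(x+U\omega)\big)^{1/2}>0.
\]
Let $\D$ be the open set of pairs $(x,U)$ with $U$ invertible and all $t_j>0$. Thus each slack has to be positive only on average. By Jensen's inequality, $(x,U)\in\D$ implies $x\in X^\circ$. On $\D$ put
\begin{equation}\label{def}
y_j=\frac{\kappa\sigma_j}{t_j},\qquad \Psi(x,U)=\frac1p\sum_{j=1}^my_j^p-\ln|\det U|,\qquad \Phi(x)=\inf_{U:(x,U)\in\D}\Psi(x,U).
\end{equation}
Here $\kappa=1/(10K)$, where $K=K(d)$ is a positive integer such that $\|P(\omega)\|_2\le K\|P(\omega)\|_1$ for all polynomials $P$ of degree at most $d$ (Lemma \ref{moments}). The exponent $p$ is the least even integer with $p\ge C_0\ln(2mn)$, where $C_0=C_0(d)$ is sufficiently large. The constants hidden in $\lesssim$ in Sections 2 and 3 do not depend on $C_0$. We also put $\ell=\lceil1+\ln n\rceil$.

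The function $\Psi$ depends on $U$ only through $UU^T$, and it is unchanged when a constraint is multiplied by a positive number. We do not claim that it is jointly convex. We shall show that its Hessian is positive definite, in suitable coordinates, wherever $U$ is nearly optimal.

For $z=(h,\Delta)\in\R^n\times\R^{n\times n}$ let
\[
\|z\|^2=\|h\|^2+\|\Delta\|_F^2,\qquad \|z\|_*^2=\|h\|^2+\ell\|\Delta\|_F^2 .
\]
Polynomials inside an expectation are evaluated at $\omega$ unless stated otherwise. Gaussian integration by parts, conditional on $\varrho$, gives
\begin{equation}\label{stein}
\E[P\omega]=\E[\varrho^2\na P],\qquad\text{where }\ 3/7\le\varrho^2\le12/7 .
\end{equation}

\begin{lem}\label{moments}
Let $P$ and $\tilde P$ be polynomials of degree at most $d$, and let $W$ be a polynomial vector field. Then\\
(1) $\|P\|_4\lesssim\|P\|_1$, and hence $\E|P\tilde P|\lesssim\|P\|_1\|\tilde P\|_1$;\\
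(2) $\E\|\na P\|^2\asymp\E\Var(P\mid\varrho)$ and $\E\|\na^2P\|_F^2\lesssim\Var P$;\\
(3) $\Var P\lesssim\E\|\na P\|^2+\E(\omega^T\na P)^2$;\\
(4) $\E(\omega^TW)^2\lesssim\E\|W\|^2+\E\|\na W\|_F^2+\E(\dv W)^2$;\\
(5) $\|(h+\Delta\omega)^T\na P\|_2\lesssim\|z\|\,(\Var P)^{1/2}$.
\end{lem}

\begin{proof}
We use standard facts on Gaussian polynomials, for which see \cite{Bog}.

(1) Gaussian hypercontractivity gives $\E[P^4\mid\varrho]\le9^d(\E[P^2\mid\varrho])^2$. The function $\E[P^2\mid\varrho]$ is a nonnegative polynomial in $\varrho$ of degree at most $2d$, so its maximum on the range of $\varrho$ is at most $C$ times its mean. Hence $\|P\|_4\lesssim\|P\|_2$. Now use $\|P\|_2\le\|P\|_1^{1/3}\|P\|_4^{2/3}$.

(2) Condition on $\varrho$ and expand in Hermite polynomials of $g$. A component of degree $k$ contributes $k$ times its variance to the mean square of the gradient in $g$, and $k(k-1)$ times its variance to that of the Hessian.

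(3) This is the Poincar\'e inequality for the product measure of $(g,\varrho)$.

(4) Condition on $\varrho$ and use $\E(g^TV-\dv V)^2=\E\|V\|^2+\E\tr((\na V)^2)$ for the field $V(g)=\varrho W(\varrho g)$.

(5) Apply (4) to $W=\Delta^T\na P$, and then use (2).
\end{proof}

Next consider one convex polynomial $c$ of degree at most $d$, normalized by $\Var c(\omega)=1$. Define
\[
H=\E\na^2c,\qquad B=H+\E[\na c\,\na c^T],\qquad Q(\Delta)=\E\big[(\Delta\omega)^T\na^2c\,(\Delta\omega)\big].
\]
For a direction $z=(h,\Delta)$ put
\[
v=h+\Delta\omega,\qquad \xi_k=D^kc(\omega)[v,\ldots,v],\qquad M=h^TBh+\tr(\Delta^TB\Delta)+\E\xi_2 .
\]
Each $\xi_k$ is a polynomial in $\omega$ of degree at most $d$, and $\xi_2\ge0$ by convexity.

\begin{lem}\label{one}
(1) $\tr B\asymp1$. In particular, $\tr H\lesssim1$ and $B\lesssim I$.\\
(2) $Q(\Pi)\lesssim\tr(H\Pi)$ for every orthogonal projection $\Pi$.\\
(3) $\E(\na c^T\Delta\omega)^2\lesssim\tr(\Delta^TB\Delta)$ and $\Var\xi_1\lesssim h^THh+\tr(\Delta^TB\Delta)$. Moreover, $\E\xi_1^2\lesssim\min\{M,\|z\|^2\}$.\\
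(4) $\|\xi_3\|_2\lesssim\|z\|M$.
\end{lem}

\begin{proof}
(1) Let $\varphi(r)=\E c(rg)$. Then $\varphi'(r)=r\,\E\tr\na^2c(rg)\ge0$ for $r\ge0$, so $\tr H\asymp\E|\varphi'(\varrho)|$. All norms on univariate polynomials of degree at most $d$ modulo constants are equivalent. Hence $(\tr H)^2\asymp\Var\varphi(\varrho)$. The law of total variance and Lemma \ref{moments}(2) give $1\asymp\E\|\na c\|^2+(\tr H)^2$, which implies the claim.

(2) The polynomial $\theta(s)=\E c(\omega+s\Pi\omega)$ is convex. It is symmetric about $s=-1$, because $I-2\Pi$ is orthogonal. Therefore $0\le\theta'\le\theta'(0)$ on $[-1,0]$, and Markov's inequality for the derivative of a polynomial gives $\theta''(0)\le d^2\theta'(0)$. Here $\theta''(0)=Q(\Pi)$, and $\theta'(0)\le2\tr(H\Pi)$ by \eqref{stein}.

(3) Write $A=\na^2c(\omega)\succeq0$. Both $\|\Delta^TA\|_F^2$ and $(\tr\Delta^TA)^2$ are at most $\tr A\cdot\tr(\Delta^TA\Delta)$. By Lemma \ref{moments}(1), the mean of this product is at most $C\tr H\cdot\tr(\Delta^TH\Delta)$. Lemma \ref{moments}(4) with $W=\Delta^T\na c$ now gives the first bound. Lemma \ref{moments}(3) and (1) give
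\[
\Var(\na c^Th)\lesssim\E\|Ah\|^2+\E(\omega^TAh)^2\le\E\big[(\tr A+\omega^TA\omega)\,h^TAh\big]\lesssim(\tr H+Q(I))\,h^THh .
\]
The last factor in parentheses is at most $C$ by parts (1) and (2). The remaining bounds follow from $\xi_1=\na c^Th+\na c^T\Delta\omega$, $\E(\na c^Th)^2\le h^TBh$ and $B\lesssim I$.

(4) Differentiating the polynomial $\xi_2$ with respect to $\omega$ gives
\[
\xi_3=v^T\na\xi_2-2(\Delta v)^TAv .
\]
By Lemma \ref{moments}(5) and (1), the first term has $L^1$ norm at most $C\|z\|\,\E\xi_2$. For the second, let $b_i$ be the columns of $\Delta$, so that $\Delta v=\sum_iv_ib_i$. The triangle inequality and Lemma \ref{moments}(1) give
\[
\big(\E(\Delta v)^TA\,\Delta v\big)^{1/2}\le\sum_i\big(\E[v_i^2\,b_i^TAb_i]\big)^{1/2}\lesssim\sum_i\|v_i\|_2\,(b_i^THb_i)^{1/2}\le\|z\|\big(\tr(\Delta^TH\Delta)\big)^{1/2}.
\]
The Cauchy--Schwarz inequality then yields $\E|(\Delta v)^TAv|\lesssim\|z\|M$. Finally, $\|\xi_3\|_2\le K\|\xi_3\|_1$.
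\end{proof}

Part (1) is the reason for the random radius $\varrho$: for a purely Gaussian perturbation, $\tr H$ can be of order $\sqrt n$. Part (2) uses the fact that $\na^2c$ is a Hessian, and it fails for general positive semidefinite matrix polynomials. The next lemma extends part (2) to all directions.

\begin{lem}\label{avg}
Consider finitely many normalized convex polynomials, with weights $w_j\ge0$ such that $\sum_jw_jB_j\preceq bI$. Then, for every $z=(h,\Delta)$,
\[
\sum_jw_jQ_j(\Delta)\lesssim b\ell\|\Delta\|_F^2\qquad\text{and}\qquad\sum_jw_jM_j\lesssim b\|z\|_*^2 .
\]
\end{lem}

\begin{proof}
The quadratic form $\bar Q=\sum_jw_jQ_j$ is positive semidefinite, so $\bar Q^{1/2}$ is a seminorm. By Lemma \ref{one}(2), $\bar Q(\Pi)\lesssim bk$ for projections of rank $k$.

Let $\Delta\succeq0$ have eigenvalues $\delta_1\ge\cdots\ge\delta_n\ge\delta_{n+1}=0$. Then $\Delta=\sum_k(\delta_k-\delta_{k+1})\Pi_k$ with $\Pi_k$ a projection of rank $k$. Therefore
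\[
\bar Q(\Delta)^{1/2}\lesssim\sqrt b\sum_k(\delta_k-\delta_{k+1})\sqrt k\le\sqrt b\sum_k\frac{\delta_k}{\sqrt k}\le\sqrt{b\ell}\,\|\Delta\|_F .
\]
For any $\Delta$, two integrations by parts give
\[
Q(\Delta)=\E[\varrho^2\tr(\Delta^T\na^2c\,\Delta)]+\sum_{i,i',k,k'}\Delta_{ik}\Delta_{i'k'}\,\E[\varrho^4\partial_i\partial_k\partial_{i'}\partial_{k'}c].
\]
If $\Delta$ is antisymmetric, the last sum vanishes, and so $\bar Q(\Delta)\le2b\|\Delta\|_F^2$. Every matrix is the sum of a positive semidefinite, a negative semidefinite and an antisymmetric matrix, none with larger Frobenius norm. This proves the first bound. The second follows from $\E\xi_2\le2h^THh+2Q(\Delta)$.
\end{proof}

Now fix $(x,U)\in\D$. We apply the preceding notation to the normalized polynomials $\hat c_j(u)=c_j(x+Uu)/\sigma_j$, which satisfy $\E\hat c_j=-\kappa/y_j$. Put $w_j=y_j^p$. For a direction $z=(h,\Delta)$, primes denote derivatives at $s=0$ along the line
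\[
s\mapsto\big(x+sUh,\ U(I+s\Delta)\big).
\]
Let $\lambda_j=\ln y_j$. Dropping the index $j$, put $\alpha=\Cov(\hat c,\xi_1)$ and $\beta=(y/\kappa)\E\xi_1$. Differentiation of $\ln\sigma-\ln t$ gives
\begin{align}
\lambda'&=\alpha+\beta,\label{l1}\\
\lambda''&=\Var\xi_1-2\alpha^2+\beta^2+\Cov(\hat c,\xi_2)+(y/\kappa)\E\xi_2,\label{l2}\\
\lambda'''&=3\Cov(\xi_1,\xi_2)+\Cov(\hat c,\xi_3)-6\alpha\big(\Var\xi_1+\Cov(\hat c,\xi_2)\big)+8\alpha^3\nonumber\\
&\qquad+(y/\kappa)(\E\xi_3+3\beta\E\xi_2)+2\beta^3.\nonumber
\end{align}
We have $\alpha^2\le\Var\xi_1$ and $\|\xi_2\|_2\le K\E\xi_2$. Hence Lemma \ref{one}(3) and (4), applied term by term, give
\begin{equation}\label{lb}
|\lambda'|\lesssim(1+y)\|z\|,\qquad(\lambda')^2+|\lambda''|\lesssim(1+y)^2M,\qquad|\lambda'''|\lesssim\|z\|M\ \text{ if }y\le2 .
\end{equation}
The derivatives of $\Psi$ are
\begin{equation}\label{dpsi}
\begin{aligned}
\Psi'&=\sum_jw_j\lambda_j'-\tr\Delta,\qquad\quad\Psi''=\sum_jw_j\big(p(\lambda_j')^2+\lambda_j''\big)+\tr\Delta^2,\\
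\Psi'''&=\sum_jw_j\big(p^2(\lambda_j')^3+3p\lambda_j'\lambda_j''+\lambda_j'''\big)-2\tr\Delta^3 .
\end{aligned}
\end{equation}
For $h=0$, \eqref{l1} and \eqref{stein} show that $\lambda_j'=\tr(T_j\Delta)$, where
\[
T_j=\E\Big[\varrho^2\Big(\big(\hat c_j-\E\hat c_j+y_j/\kappa\big)\na^2\hat c_j+\na\hat c_j\na\hat c_j^T\Big)\Big].
\]
So the gradient of $\Psi$ with respect to $\Delta$ is the symmetric matrix
\[
G(x,U)=\sum_jw_jT_j-I .
\]
We call $(x,U)\in\D$ \emph{balanced} if $\|G(x,U)\|\le1/2$. Let $J=\{j:y_j\ge1/2\}$.

\begin{lem}\label{weights}
At a balanced pair, $y_j\le2$ for all $j$, and
\[
\sum_jw_j\lesssim n,\qquad I\lesssim\sum_{j\in J}w_jB_j\preceq\sum_jw_jB_j\lesssim I,\qquad\sum_{j\notin J}w_jB_j\lesssim m2^{-p}I .
\]
\end{lem}

\begin{proof}
The last bound follows from $B_j\lesssim I$. For a vector $u$, the polynomial $q=u^T\na^2\hat c_j\,u$ is nonnegative, so $\E|(\hat c_j-\E\hat c_j)q|\le K\E q$. Since $y_j/\kappa\ge5K$ for $j\in J$, we obtain
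\[
-2KB_j\preceq T_j\lesssim(1+y_j)B_j\quad\text{for all }j,\qquad T_j\succeq\tfrac37B_j\quad\text{for }j\in J .
\]
For large $C_0$ it follows that $\frac37\sum_{j\in J}w_jB_j\preceq G+I+Cm2^{-p}I\preceq2I$. Thus $\sum_jw_jB_j\lesssim I$. Taking traces and using Lemma \ref{one}(1) gives $\sum_jw_j\le Cn\le2^p$, and so $y_j\le2$. Now $\frac12I\preceq\sum_jw_jT_j\lesssim\sum_jw_jB_j$. Removing the terms with $j\notin J$ gives the remaining bound when $C_0$ is large.
\end{proof}

The following proposition is the main estimate.

\begin{pro}\label{main}
Let $(x,U)$ be balanced, and put $\Gamma=\sum_jw_j(\lambda_j')^2$.\\
(1) For every direction $z$,
\[
\Gamma\lesssim\|z\|_*^2,\quad|\Psi'|\lesssim\sqrt n\,\big(\sqrt\Gamma+\|\Delta\|_F\big),\quad|\Psi''|\lesssim p\|z\|_*^2,\quad|\Psi'''|\lesssim p\|z\|\big(p\Gamma+\|z\|_*^2\big).
\]
(2) If $\Delta$ is symmetric, then $p\Gamma+\|\Delta\|_F^2\lesssim\Psi''$ and $\|z\|_*^2\lesssim\ell\,\Psi''$.
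\end{pro}

\begin{proof}
Lemmas \ref{avg} and \ref{weights} give
\begin{equation}\label{sumM}
\sum_jw_jM_j\lesssim\|z\|_*^2,\qquad\sum_{j\notin J}w_jM_j\lesssim m2^{-p}\|z\|_*^2 .
\end{equation}
Part (1) follows from \eqref{lb}, \eqref{dpsi}, \eqref{sumM} and $\sum_jw_j\lesssim n$.

For (2), first let $j\in J$. The last two terms of \eqref{l2} sum to at least $(5K-K)\E\xi_2\ge\E\xi_2$. Also $\Var\xi_1\ge\alpha^2$ and $\beta^2-\alpha^2=(\lambda')^2-2\alpha\lambda'$. Hence
\[
p(\lambda')^2+\lambda''\ge p(\lambda')^2-2\alpha\lambda'+\E\xi_2\ge\frac p2(\lambda')^2+\E\xi_2-\frac2p\Var\xi_1 .
\]
For $j\notin J$ we use $\lambda_j''\ge-CM_j$. With
\[
Z=\|\Delta\|_F^2+\frac p2\Gamma+\sum_{j\in J}w_j\E\xi_{2,j},
\]
this gives
\begin{equation}\label{low}
\Psi''\ge Z-\frac2p\sum_{j\in J}w_j\Var\xi_{1,j}-Cm2^{-p}\|z\|_*^2 .
\end{equation}

We now bound the two error terms by multiples of $Z$. Since $h=v-\Delta\omega$, we have $h^TH_jh\le2\E\xi_{2,j}+2Q_j(\Delta)$. Lemmas \ref{avg}, \ref{weights} and \ref{one}(3) then give
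\begin{equation}\label{Hh}
\sum_{j\in J}w_j\,h^TH_jh\lesssim\ell Z,\qquad\sum_{j\in J}w_j\Var\xi_{1,j}\lesssim\ell Z .
\end{equation}
For $j\in J$ we have $|\E\xi_1|=(\kappa/y)|\lambda'-\alpha|\le|\lambda'|+|\alpha|$, and so $\E\xi_1^2\lesssim(\lambda')^2+\Var\xi_1$. By Lemma \ref{one}(3),
\[
\E(\na\hat c^Th)^2\le2\E\xi_1^2+2\E(\na\hat c^T\Delta\omega)^2\lesssim(\lambda')^2+\Var\xi_1+\tr(\Delta^TB\Delta).
\]
Sum this over $J$ with the weights $w_j$, and use \eqref{Hh} and Lemma \ref{weights}. The result is
\[
\|h\|^2\lesssim\sum_{j\in J}w_j\,h^TB_jh\lesssim\ell Z .
\]
Thus $\|z\|_*^2\lesssim\ell Z$, and \eqref{low} becomes $\Psi''\ge(1-C\ell/p-C\ell m2^{-p})Z$. The right side is at least $Z/2$ when $C_0$ is large. Both assertions follow.
\end{proof}

\begin{lem}\label{ell}
Let $(x,U)\in\D$ and $Y=\max\{1,y_1,\ldots,y_m\}$. Then $x+Uu\in X$ whenever $\|u\|\le1/(CY)$. Consequently $\|U\|\lesssim Y\diam X$, the least singular value of $U$ is at most $CY\dist(x,\partial X)$, and
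\begin{equation}\label{coer}
\Psi(x,U)\ge Y^p/p-1-n\ln(CY\diam X).
\end{equation}
\end{lem}

\begin{proof}
Let $\|u\|\le1$. Jensen's inequality, Taylor's formula and repeated use of Lemma \ref{moments}(5) give
\[
\hat c_j(u)\le\E\hat c_j(\omega+u)=\sum_{k=0}^d\frac1{k!}\E\big[(u^T\na)^k\hat c_j\big]\le-\kappa/y_j+C\|u\| .
\]
This proves the inclusion. The bound on the least singular value follows by considering a supporting hyperplane of $X$ at a boundary point nearest to $x$. The other two bounds are immediate.
\end{proof}

\begin{thm}\label{barrier}
For each $x\in X^\circ$, the equation $G(x,U)=0$ has exactly one positive definite solution $U(x)$ with $(x,U(x))\in\D$, and $\Phi(x)=\Psi(x,U(x))$. The function $\Phi$ is smooth and strictly convex, tends to $+\infty$ at $\partial X$, and satisfies
\begin{equation}\label{sc}
|D^3\Phi[h,h,h]|\lesssim p\,\ell^{3/2}\big(D^2\Phi[h,h]\big)^{3/2},\qquad\big(D\Phi[h]\big)^2\lesssim n\,D^2\Phi[h,h].
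\end{equation}
Hence $Cp^2\ell^3\Phi$ is a self-concordant barrier for $X$ with parameter
\[
\nu=O(np^2\ell^3)=O\big(n\ln^5(2mn)\big).
\]
\end{thm}

\begin{proof}
Fix $x\in X^\circ$. The set $\mathcal S=\{U\succ0:(x,U)\in\D\}$ is nonempty, open and convex, because each $t_j$ is concave. On a sublevel set of $\Psi(x,\cdot)$, Lemma \ref{ell} bounds $Y$ and $\|U\|$ from above. Then $\det U$ and $t_j\ge\kappa\sigma_j/Y$ are bounded away from zero. So the sublevel sets are compact subsets of $\mathcal S$.

Near any $U\in\mathcal S$, both $U'\mapsto(U')^2$ and $\Delta\mapsto U(I+\Delta)^2U$, with $\Delta$ symmetric, are smooth charts for the covariance matrix. Thus $U$ is critical exactly when $G(x,U)=0$. By Proposition \ref{main}(2), every critical point is a nondegenerate local minimizer. Each trajectory of the negative gradient flow stays in a compact set and therefore converges to one of these points. Their basins of attraction are disjoint open sets covering the connected set $\mathcal S$. Hence there is exactly one critical point, and it is the global minimizer. The implicit function theorem shows that $U(x)$ and $\Phi$ are smooth.

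At $U(x)$ we have $Y\le2$. So Lemma \ref{ell} gives $\det U(x)\to0$ as $x\to\partial X$, and $\Phi(x)\ge-\ln\det U(x)\to+\infty$.

Now put $U=U(x)$ and $\psi(h,\Delta)=\Psi(x+Uh,U(I+\Delta))$ for symmetric $\Delta$. For fixed $h$ we can write $\Phi(x+sUh)=\psi(z(s))$, where $z(s)=(sh,\Delta(s))$, $\Delta(0)=0$ and $\na_\Delta\psi(z(s))=0$. The vector $\ddot z$ has zero $h$-component. Hence $D\psi[\ddot z]=0$, and differentiating $\na_\Delta\psi(z(s))=0$ gives $D^2\psi[\dot z,\ddot z]=0$. The first three derivatives of $\Phi(x+sUh)$ at $s=0$ are therefore $\Psi'$, $\Psi''$ and $\Psi'''$ in the direction $\dot z(0)$.

By Proposition \ref{main}, $\Psi''>0$ for $h\ne0$, $(\Psi')^2\lesssim n\Psi''$, and $|\Psi'''|\lesssim p\,(\ell\Psi'')^{1/2}\,\ell\Psi''$. This is \eqref{sc}. The last assertion follows by scaling.
\end{proof}

\section{An interior-point relaxation algorithm}

Theorem \ref{barrier} shows that minimizing $a^Tx/\mu+\Phi(x)$ is equivalent to finding a critical point of $a^Tx/\mu+\Psi(x,U)$. The algorithm works with the second form. It updates $x$ and $U$ together and never computes $U(x)$ exactly.

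\subsection{The search direction}

Fix $a\in\R^n$, $\mu>0$ and $(x,U)\in\D$. For $z=(h,\Delta)$ with $\Delta$ symmetric, put
\[
x_z=x+Uh,\qquad U_z=U(I+\Delta),\qquad\psi(z)=a^Tx_z/\mu+\Psi(x_z,U_z).
\]
The \emph{residual} is $r(x,U)=\na\psi(0)$, whose matrix block is $G(x,U)$. A \emph{Newton step} solves
\begin{equation}\label{newton}
\na^2\psi(0)\,z=-r(x,U)
\end{equation}
and replaces $(x,U)$ by $(x_z,U_z)$. The system has order $n(n+3)/2$. By \eqref{l1}, \eqref{l2} and \eqref{dpsi}, its entries are rational functions of expectations of explicit polynomials in $\omega$ of degree at most $2d$. No square roots occur, since $p$ is even. Forming and solving \eqref{newton} thus takes $m(n+1)^{O(d)}+O(mp)$ operations.

\begin{lem}\label{local}
There is a constant $C_1\ge2$ such that the following holds with $\Lambda=C_1\ell$ and $L=C_1p^2\ell$. If $\|G(x,U)\|_F\le1/8$, then $\na^2\psi(0)\succeq I/\Lambda$. On the ball $\|z\|\le1/(16L)$, all pairs $(x_z,U_z)$ are balanced, $\|\na^2\psi\|\le L$, the map $\na^2\psi$ is $L$-Lipschitz, and
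\begin{equation}\label{frame}
\|r(x_z,U_z)\|\le\tfrac54\|\na\psi(z)\|,\qquad\|G(x_z,U_z)\|_F\le\tfrac54\|\na_\Delta\psi(z)\|_F .
\end{equation}
\end{lem}

\begin{proof}
The first claim is Proposition \ref{main}(2). Let $\|z\|\le1/4$, suppose that $(x_z,U_z)\in\D$, and put $S=I+\Delta$. A direction $(k,E)$ at $z$ corresponds to the direction $(S^{-1}k,S^{-1}E)$ at the pair $(x_z,U_z)$. Hence $\na_h\psi(z)$ is $S^{-1}$ times the first block of $r(x_z,U_z)$, and
\[
\na_\Delta\psi(z)=\tfrac12\big(S^{-1}G(x_z,U_z)+G(x_z,U_z)S^{-1}\big).
\]
The eigenvalues of $S^{-1}$ lie in $[4/5,4/3]$, and \eqref{frame} follows by diagonalizing $S$. If $(x_z,U_z)$ is balanced, then Proposition \ref{main}(1), which allows nonsymmetric directions, and polarization bound the second and third derivatives of $\psi$ at $z$ by $L$.

It remains to prove balance. Let $\|z\|\le1/(16L)$, and suppose that the pairs at $sz$ are balanced for $0\le s<s_0\le1$. For these $s$ we have $y_j\le2$, that is, $t_j\ge\kappa\sigma_j/2$. So the pair at $s_0z$ lies in $\D$. By \eqref{frame}, its matrix $G$ satisfies $\|G\|_F\le\frac54(\frac18+L\|z\|)<\frac14$. Balance therefore persists beyond $s_0$, and so it holds on the whole segment.
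\end{proof}

Put $\delta=1/(64L\Lambda^2)$, so that $1/\delta\asymp p^2\ell^3$.

\begin{lem}\label{step}
Write $r=r(x,U)$.\\
(1) If $\|r\|\le2\delta$, then after a Newton step the residual has norm at most $L\Lambda^2\|r\|^2\le\|r\|/32$.\\
(2) If $\|r\|\le\delta$, then there is $z^*$ with $\|z^*\|\le4\Lambda\|r\|$ and $r(x_{z^*},U_{z^*})=0$.\\
(3) If $\|r\|\le\delta$, then $\|U^Ta\|\lesssim\mu\sqrt n$ and $\|U\|\lesssim\diam X$.\\
Parts (1) and (2) also hold when $h$ is fixed at $0$ and $r$ is replaced by $G$.
\end{lem}

\begin{proof}
(1) The step has norm at most $\Lambda\|r\|\le1/(16L)$. Lemma \ref{local} gives $\|\na\psi(z)\|\le L\|z\|^2/2$, and \eqref{frame} completes the estimate.

(2) On the ball of radius $1/(8L\Lambda)$ we have $\na^2\psi\succeq I/(2\Lambda)$, and so
\[
\psi(z)\ge\psi(0)-\|r\|\,\|z\|+\|z\|^2/(4\Lambda).
\]
The minimizer over this ball thus has norm at most $4\Lambda\|r\|\le1/(16L\Lambda)$. It is an interior point, hence a critical point, and \eqref{frame} applies.

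(3) For $\Delta=0$, Proposition \ref{main}(1) gives $|\Psi'|\lesssim\sqrt n\|h\|$. This bounds $U^Ta/\mu$. The bound on $U$ follows from Lemmas \ref{weights} and \ref{ell}.

The same proofs apply to the restriction of $\psi$ to $h=0$.
\end{proof}

\subsection{The merit function}

We return to \eqref{nlp}, which may be infeasible. Let $\Theta\ge1$ bound the sum of the absolute values of the coefficients of each of $f,c_1,\ldots,c_m$. Given $\eps\in(0,1)$, put $c_0=0$ and
\[
V(x)=\max_{0\le j\le m}c_j(x),\qquad\phi(x)=\rho f(x)+V(x),\qquad\rho=\frac{\eps}{3\Theta}.
\]
Thus $V$ measures the constraint violation. As in \cite{LD}, the penalty parameter multiplies the objective. All minima of $V$ and $\phi$ are taken over $[0,1]^n$.

\begin{lem}\label{merit}
If $\hat x\in[0,1]^n$ and $\phi(\hat x)\le\min\phi+\rho\eps$, then $V(\hat x)\le\min V+\eps$. If \eqref{nlp} is feasible with optimal value $f^*$, then also $f(\hat x)\le f^*+\eps$.
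\end{lem}

\begin{proof}
For every $x$ in the box, $V(\hat x)\le V(x)+\rho(2\Theta+\eps)\le V(x)+\eps$. If $x^*$ solves \eqref{nlp}, then $\rho f(\hat x)\le\phi(\hat x)\le\phi(x^*)+\rho\eps=\rho(f^*+\eps)$.
\end{proof}

Let $N=n+1$ and $u=(x,\vartheta)\in\R^N$. Define $\hat X$ by the $m'=m+1+2N$ convex polynomial inequalities
\begin{equation}\label{lift}
\rho f(x)+c_j(x)-3\Theta+6\Theta\vartheta\le0\quad(0\le j\le m),\qquad u_i-1\le0,\quad-u_i\le0\quad(1\le i\le N).
\end{equation}
Let $\bar a$ be the vector with $\bar a^Tu=-6\Theta\vartheta$. Since $|\phi|\le2\Theta$ on the box,
\begin{equation}\label{epi}
\phi(x)\le3\Theta+\bar a^Tu\ \text{ on }\hat X,\qquad\min\phi=3\Theta+\min_{u\in\hat X}\bar a^Tu .
\end{equation}
At $u=0$ all constraints in \eqref{lift} are strict, except the constraints $-u_i\le0$. So the system is strictly feasible, whatever the original problem may be.

\subsection{The algorithm}

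We apply Section 2 and Subsection 3.1 to \eqref{lift}, with $(N,m')$ in place of $(n,m)$. Let $e\in\R^N$ be the vector of ones. For a sufficiently large constant $C_2=C_2(d)$ put
\[
\eta=\frac{\delta}{C_2\lceil\sqrt N\rceil},\qquad\mu_0=\frac1{C_2},\qquad\mu_1=\frac{C_2N\Theta}{\delta},\qquad\mu_2=\frac{\rho\eps}{C_2N}.
\]

\begin{alg}\label{alg}
(An interior-point relaxation algorithm for problem \eqref{nlp})
\begin{description}
\item[Step 1] Set $a=e$, $\mu=\mu_0$, $u=\mu_0e$ and $U=(\mu_0/\kappa)I$.
\item[Step 2] While $\mu<\mu_1$, set $\mu:=(1+\eta)\mu$ and take one Newton step \eqref{newton}.
\item[Step 3] Set $a:=\bar a$ and take one Newton step.
\item[Step 4] While $\mu>\mu_2$, set $\mu:=\mu/(1+\eta)$ and take one Newton step.
\item[Step 5] Return the first $n$ components $\hat x$ of $u$. If $V(\hat x)>\eps$, report that \eqref{nlp} is infeasible.
\end{description}
\end{alg}

Step 2 follows a central path from a corner of the box towards the minimizer of $\Phi$. Step 4 follows the central path of the true objective. This is the usual two-phase scheme \cite{NN}. The iterates are interior to $\hat X$, but their $x$-components may violate the constraints $c_j\le0$.

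\section{Convergence and complexity}

We first show that the barrier can be evaluated at any interior point, so that it can be used in other barrier methods. We then analyze Algorithm \ref{alg}.

\subsection{Convergence of the inner minimization}

\begin{thm}\label{evaluate}
In the setting of Section 2, suppose that $X$ contains the ball of radius $R_0$ about $x$ and lies in the ball of radius $R_1$ about $x$. Let $0<\eps<1$. A deterministic algorithm, using a number of operations polynomial in $m$, $n$, $\ln(2R_1/R_0)$ and $\ln(1/\eps)$, computes an invertible matrix $U$ together with the value, gradient and Hessian of $h\mapsto\Phi(x+Uh)$ at $h=0$, each to accuracy $\eps$. The value requires one logarithm.
\end{thm}

\begin{proof}
In this proof, ``poly'' means a bound polynomial in $m$, $n$ and $\ln(2R_1/R_0)$.

For $\|u\|\le R_0$, convexity gives $2c_j(x)\le c_j(x+u)\le0$. Equivalence of norms on univariate polynomials, applied along each line through $x$, then gives
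\[
|c_j(x+u)-c_j(x)|\lesssim|c_j(x)|\big(\|u\|/R_0+\|u\|^d/R_0^d\big)\qquad\text{for all }u .
\]
So for $U_0=R_0I/(C\lceil\sqrt n\rceil)$ we have $(x,U_0)\in\D$ and all $y_j\le1$. Hence $\Psi(x,U_0)\le m+n\ln(C\lceil\sqrt n\rceil/R_0)$. By \eqref{coer}, the difference $\Psi(x,U_0)-\Phi(x)$ is at most poly. Also by \eqref{coer}, there is $\Omega\le\text{poly}$ such that $Y^p\le\Omega$ for every $U$ with $\Psi(x,U)\le\Psi(x,U_0)$.

Consider such a $U$ and a symmetric $\Delta$ with $\|\Delta\|_F\le1/(Cp\Omega)$. The first bound in \eqref{lb} shows that $y_j^p\le2\Omega$ along the segment $U(I+s\Delta)$, $0\le s\le1$. In particular, the segment stays in $\D$. Lemma \ref{avg}, applied to a single polynomial, gives $M_j\lesssim\|z\|_*^2$. Thus \eqref{lb} and \eqref{dpsi} bound the second derivative of $\Psi$ along the segment by $\text{poly}\cdot\|\Delta\|_F^2$. They also give $\|G(x,U)\|_F\le\text{poly}$.

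It follows that a gradient step $U:=U(I-\tau G)$, with a fixed step size $\tau=1/\text{poly}$, lowers $\Psi$ by at least $\tau\|G\|_F^2/2$. Starting from $U_0$, we reach $\|G\|_F\le\delta$ after poly such steps. By Lemma \ref{step}(1), Newton steps with $h=0$ then reduce $\|G\|_F$ below any $\eps'\in(0,\delta)$ in $O(\ln(1/\eps'))$ steps.

Take $a=0$ in the definition of $\psi$. Lemma \ref{step}(2) and Theorem \ref{barrier} show that the optimal covariance corresponds to a point $z^*=(0,\Delta^*)$ with $\|z^*\|\le4\Lambda\eps'$. The three required quantities are $\psi(z^*)$, $\na_h\psi(z^*)$, and the Schur complement of the $\Delta$-block in $\na^2\psi(z^*)$. By Lemma \ref{local}, they differ from the same expressions at $z=0$ by at most $p^{O(1)}\eps'$. It remains to choose $\eps'=\eps/p^{O(1)}$.
\end{proof}

\subsection{Complexity of the whole algorithm}

\begin{thm}\label{complexity}
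Let $f,c_1,\ldots,c_m$ be convex polynomials of degree at most $d$, and let $0<\eps<1$. Algorithm \ref{alg} stops after
\[
O\big(\sqrt n\,\ln^5(2mn)\,\ln(2mn\Theta/\eps)\big)
\]
Newton steps, each costing a number of operations polynomial in $m$ and $n$. Its output $\hat x$ lies in $[0,1]^n$, and one of the following holds.\\
(1) $V(\hat x)\le\eps$, and $f(\hat x)\le f(x)+\eps$ for every feasible point $x$ of \eqref{nlp}.\\
(2) $V(\hat x)>\eps$, problem \eqref{nlp} is infeasible, and $V(\hat x)\le\min V+\eps$.
\end{thm}

\begin{proof}
We show that $\|r\|\le\delta$ after Step 1 and after every Newton step.

At the initial pair, the constraint $-u_i\le0$ has mean slack $\mu_0$ and standard deviation $\mu_0/\kappa$. So its ratio $y$ and its weight $w$ equal $1$, and $\lambda'=\Delta_{ii}-h_i/\kappa$. The sum of these terms is $\tr\Delta-e^Th/\kappa$. It cancels the derivative $-\tr\Delta$ of the log-determinant term and the derivative $e^Th/\kappa$ of the objective.

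Each other polynomial in \eqref{lift}, divided by $\Theta$ if it is one of the first $m+1$, is at most $-1$ at the origin. The sum of the absolute values of its coefficients is at most $11$. Its value at $\mu_0(e+\omega/\kappa)$ therefore differs from its value at the origin by at most $C\mu_0$ in $L^2$. For large $C_2$, its mean slack is positive and its ratio $y$ is at most $1/2$. By \eqref{lb}, the initial residual has norm at most $Cm'2^{-p}$. This is at most $\delta$ when $C_0$ is large, because $1/\delta\lesssim p^5$.

Suppose now that $\|r\|\le\delta$. An update of $\mu$ in Step 2 or Step 4 changes the residual by at most $\eta\|U^Ta\|/\mu\lesssim\eta\sqrt N$, by Lemma \ref{step}(3). The change of objective in Step 3 alters it by
\[
\|U^T(\bar a-e)\|/\mu\lesssim\sqrt N\,(6\Theta+\sqrt N)/\mu_1\lesssim\delta/C_2 .
\]
For large $C_2$ both changes are at most $\delta$. By Lemma \ref{step}(1), the next Newton step is well defined and restores $\|r\|\le\delta$.

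At termination, Lemma \ref{step}(2) gives a pair $(u^*,U^*)$ with zero residual and $u^*=u+Uh^*$, where $\|h^*\|\le1$. By Theorem \ref{barrier}, $U^*$ is optimal for $u^*$ and $\na\Phi(u^*)=-\bar a/\mu$. A $\nu$-self-concordant barrier $F$ satisfies $\na F(u^*)^T(u'-u^*)\le\nu$ for all $u'$ in its domain \cite[Theorem 4.2.4]{Nes}. Dividing by the scaling factor in Theorem \ref{barrier} gives
\[
\bar a^T(u^*-u')=\mu\na\Phi(u^*)^T(u'-u^*)\le C\mu N\qquad\text{for all }u'\in\hat X .
\]
Also $|\bar a^T(u-u^*)|\le\|U^T\bar a\|\lesssim\mu\sqrt N$. Since $u\in\hat X$ and $\mu\le\mu_2$, \eqref{epi} yields $\phi(\hat x)\le\min\phi+\rho\eps$ for large $C_2$. Lemma \ref{merit} now gives the two alternatives.

Finally, the number of steps is $O\big(\eta^{-1}\ln(\mu_1^2/(\mu_0\mu_2))\big)$. Here $\eta^{-1}=O(\sqrt N\,p^2\ell^3)$ and $p,\ell=O(\ln(2mn))$, which gives the stated bound.
\end{proof}

\section{Three examples}

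\begin{example}\label{ex1}
Let $c_1(x)=x_1^4-x_2$ and $c_2(x)=x_2-1$. At the point $(s,s^4+1/2)$ and in the direction $(1,4s^3)$, the logarithmic barrier \eqref{logbar} has second derivative $24s^2+O(s^6)$ and third derivative $48s+O(s^9)$. The ratio of the third derivative to the $3/2$ power of the second grows like $s^{-2}$ as $s\downarrow0$. So no multiple of \eqref{logbar} is self-concordant. The curvature of $x_1^4$ vanishes at $x_1=0$, and the Hessian at a single point cannot detect the nearby boundary. The matrices $H_j$ average the curvature over a region of the appropriate size, which removes this defect.
\end{example}

\begin{example}
For linear constraints $c_j(x)=a_j^Tx-b_j$, definition \eqref{def} becomes
\[
\Phi(x)=\min_U\ \frac1p\sum_j\Big(\frac{\kappa\|U^Ta_j\|}{b_j-a_j^Tx}\Big)^p-\ln|\det U| .
\]
This is the determinant formulation of Lewis weights \cite{CP}. Up to normalization, $\Phi$ is the barrier of Lee and Sidford \cite{LS}. Theorem \ref{barrier} recovers the order of their parameter.
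\end{example}

\begin{example}
Every self-concordant barrier for the cube $[0,1]^n$ has $\nu\ge n$ \cite[Proposition 2.3.6]{NN}. So Theorem \ref{barrier} is optimal up to its logarithmic factor. Even for the single inequality $\sum_ix_i^4\le1$, Bubeck, Cohen, Lee and Li \cite{BCLL} showed that every symmetric barrier has parameter at least of order $n$, up to logarithmic factors. Our barrier inherits the symmetries of that inequality. It therefore attains their bound up to such factors.
\end{example}

\section{Conclusion}

We have constructed a self-concordant barrier for arbitrary convex polynomial inequalities of fixed degree. It is computable in deterministic polynomial time, and its parameter matches that of the universal barrier up to a logarithmic factor. The associated relaxation method takes nearly $\sqrt n\ln(1/\eps)$ Newton steps, with only polylogarithmic dependence on the number of constraints. The same bound holds for degenerate and for infeasible programs.

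The result has limits. The polynomials must be convex on all of $\R^n$, and the constants grow with $d$. Each step involves a matrix variable, so we do not claim a smaller total operation count than that of cutting-plane methods. We have not tested the method numerically. Two natural next questions are whether the construction extends to polynomials that are convex only on the feasible set, and whether it extends to convex polynomial matrix inequalities.

\begin{thebibliography}{99}\small
\bibitem{AH} J. Abernethy and E. Hazan, Faster convex optimization: simulated annealing with an efficient universal barrier, Proc. ICML, 2016.
\bibitem{AP} A. A. Ahmadi and P. A. Parrilo, A convex polynomial that is not sos-convex, Math. Program., 135 (2012).
\bibitem{Ans} K. M. Anstreicher, The volumetric barrier for convex quadratic constraints, Math. Program., 100 (2004).
\bibitem{Bog} V. I. Bogachev, Gaussian Measures, American Mathematical Society, 1998.
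\bibitem{BCLL} S. Bubeck, M. B. Cohen, Y. T. Lee and Y. Li, An homotopy method for $\ell_p$ regression provably beyond self-concordance and in input-sparsity time, Proc. STOC, 2018.
\bibitem{BE} S. Bubeck and R. Eldan, The entropic barrier: exponential families, log-concave geometry, and self-concordance, Math. Oper. Res., 44 (2019).
\bibitem{CB} E. Challis and D. Barber, Gaussian Kullback--Leibler approximate inference, J. Mach. Learn. Res., 14 (2013).
\bibitem{CM} C. Chen and O. L. Mangasarian, A class of smoothing functions for nonlinear and mixed complementarity problems, Comput. Optim. Appl., 5 (1996).
\bibitem{CP} M. B. Cohen and R. Peng, $\ell_p$ row sampling by Lewis weights, Proc. STOC, 2015.
\bibitem{DDLZ} Y.-H. Dai, R. Diao, X.-W. Liu and R.-J. Zhang, Polynomial iteration complexity of a path-following smoothing Newton method for symmetric cone programming, arXiv:2604.04376, 2026.
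\bibitem{DBW} J. C. Duchi, P. L. Bartlett and M. J. Wainwright, Randomized smoothing for stochastic optimization, SIAM J. Optim., 22 (2012).
\bibitem{HN} J. W. Helton and J. Nie, Semidefinite representation of convex sets, Math. Program., 122 (2010).
\bibitem{HJRT} D. den Hertog, F. Jarre, C. Roos and T. Terlaky, A sufficient condition for self-concordance, with application to some classes of structured convex programming problems, Math. Program., 69 (1995).
\bibitem{HY} O. Hinder and Y. Ye, Worst-case iteration bounds for log barrier methods on problems with nonconvex constraints, arXiv:1807.00404.
\bibitem{Jarre} F. Jarre, Interior-point methods for convex programming, Appl. Math. Optim., 26 (1992).
\bibitem{LS} Y. T. Lee and A. Sidford, Solving linear programs with $\tilde O(\sqrt{\mathrm{rank}})$ linear system solves, arXiv:1910.08033, 2019.
\bibitem{LD} X.-W. Liu and Y.-H. Dai, A primal-dual interior-point relaxation method for nonlinear programs, arXiv preprint, July 2018.
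\bibitem{Nes} Yu. Nesterov, Introductory Lectures on Convex Optimization, Kluwer, 2004.
\bibitem{NN} Yu. Nesterov and A. Nemirovskii, Interior-Point Polynomial Algorithms in Convex Programming, SIAM, 1994.
\bibitem{SSW} L. Slot, D. Steurer and M. Wiedmer, Hesse's redemption: efficient convex polynomial programming, arXiv preprint, 2025.
\bibitem{Vaidya} P. M. Vaidya, A new algorithm for minimizing convex functions over convex sets, Math. Program., 73 (1996).
\end{thebibliography}

\end{document}
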